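\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\pr}{\mathrm{pr}}
\newcommand{\D}{\Delta}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\olim}{\omega\text{-}\lim}

\title{Lacunary hyperbolic groups of integer matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finitely generated group is lacunary hyperbolic if at least one of its asymptotic cones is a real tree. Kapovich and Kleiner proved that a finitely presented group with this property is hyperbolic, and Olshanskii, Osin and Sapir asked whether the same holds for linear groups. We show that it does not: some finitely generated subgroup of $\SL_N(\Z)$ has continuum many asymptotic cones up to bi-Lipschitz equivalence, one of which is a real tree. The proof combines a one-scale form of the extremal triangle argument of Frigerio and Sisto with reflection groups whose relations are indexed by the solutions of a Diophantine equation.

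The same construction shows that freeness is undecidable for finitely generated subgroups of a fixed $\SL_N(\Z)$, even among hyperbolic ones.
\end{abstract}

\maketitle

\section{Preliminaries and statements}

Let $(X,d)$ be a geodesic metric space, and write $N_\rho(A)$ for the closed $\rho$-neighbourhood of $A\subseteq X$. If $\D$ is a geodesic triangle, $\pr(\D)$ is its perimeter and $\delta(\D)$ is the least $\delta$ such that each side lies in the $\delta$-neighbourhood of the union of the other two. Following~\cite{FS}, for $t\geq 0$ we set
$$
\Omega_X(t)=\sup\{\delta(\D):\ \pr(\D)\leq t\}.
$$
This function is non-decreasing and satisfies $\Omega_X(t)\leq t/4$. The space $X$ is \emph{hyperbolic} if $\Omega_X$ is bounded, and is a \emph{real tree} if $\Omega_X=0$.

\subsection{Hyperbolic and lacunary hyperbolic groups}

Let $X$ be the Cayley graph of a finitely generated group. Given a non-principal ultrafilter $\omega$ on $\N$ and a sequence $t_n\to\infty$, the $\omega$-limit of the spaces $(X,d/t_n)$, based at the identity, is an \emph{asymptotic cone} of the group. By a theorem of Gromov~\cite{gro1,gro2}, the group is hyperbolic exactly when all its asymptotic cones are real trees. It is called \emph{lacunary hyperbolic} when at least one of them is.

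Thomas and Velickovic~\cite{TV} showed that the two notions differ. Olshanskii, Osin and Sapir~\cite{OOS} found that lacunary hyperbolic groups can be very far from hyperbolic ones: for example, they include infinite torsion groups. On the other hand, Kapovich and Kleiner proved in the appendix to~\cite{OOS} that a finitely presented lacunary hyperbolic group is hyperbolic. The following problem is posed in~\cite[Section~7]{OOS}:
\begin{center}
\emph{Is every linear lacunary hyperbolic group hyperbolic?}
\end{center}

\subsection{The main results}

We show that the answer is negative, even over the integers. We are not aware of any earlier example over any field.

\begin{teo}\label{main:teo}
For some $N$, the group $\SL_N(\Z)$ contains a finitely generated torsion-free subgroup which is lacunary hyperbolic and not hyperbolic. This subgroup has $2^{\aleph_0}$ asymptotic cones no two of which are bi-Lipschitz equivalent.
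\end{teo}

Under the Continuum Hypothesis, no finitely generated group has more than $2^{\aleph_0}$ asymptotic cones, while a uniform lattice in an absolutely simple Lie group of higher rank has only one up to homeomorphism~\cite{KSTT}. Theorem~\ref{main:teo} needs no set-theoretic assumption. Without the requirement of linearity, a group with continuum many non-homeomorphic cones was constructed by Dru\c{t}u and Sapir~\cite{DS}.

We will deduce Theorem~\ref{main:teo} from a result which prescribes the scales at which a linear group fails to be hyperbolic.

\begin{defn}
For a group $G$, let $\calR(G)$ be the ring of functions $G\to\Z$ generated by the matrix entries of all homomorphisms $G\to\GL_m(\Z)$, $m\geq 1$. We call the elements of $\calR(\Z^d)$ \emph{exponential polynomials}.
\end{defn}

Let $\varphi\colon\Z\to\Z$ be the Fibonacci sequence, with $\varphi(0)=0$ and $\varphi(1)=1$. Looking at the powers of
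$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$,
we see that every integer polynomial in $x_1,\dots,x_d,\varphi(x_1),\dots,\varphi(x_d)$ is an exponential polynomial. For $x\in\Z^d$ we set $|x|=\sum_j|x_j|$. If $L$ is a set of positive integers, $\ell_L(t)$ denotes the largest element of $L$ not exceeding $t$, with $\ell_L(t)=1$ if there is none.

\begin{teo}\label{scales:teo}
Let $P$ be an exponential polynomial on $\Z^d$, and set
$$
L=\{5200\,(1+|x|):\ x\in\Z^d,\ P(x)=0\}.
$$
There exist $N$ and a finitely generated group $H_P\leq\SL_N(\Z)$ with a Cayley graph $X$ such that:
\begin{enumerate}
\item for every $l\in L$, the graph $X$ contains an isometrically embedded circle of length $l$;
\item $\Omega_X(t)\leq 40\,\ell_L(15t)$ for every $t\geq 0$.
\end{enumerate}
In particular, $H_P$ is hyperbolic if and only if $P$ has finitely many zeros.
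\end{teo}

Theorem~\ref{scales:teo} is proved in Section~\ref{linear:sec}, and Theorem~\ref{main:teo} in Section~\ref{cones:sec}. We now describe the two ingredients.

\subsection{Triangles at a single scale}

Frigerio and Sisto~\cite{FS} gave an elementary proof, with an explicit constant, of Gromov's theorem that $X$ is hyperbolic if $\limsup_{t\to\infty}\Omega_X(t)/t$ is small. Their idea is to take an almost extremal triangle $\D$ and to estimate $\delta(\D)$ by means of triangles whose perimeter is comparable with $\delta(\D)$ itself. Our groups have small $\Omega_X(t)/t$ only on certain ranges of scales. We therefore use their idea in the following form, which makes no assumption on $X$.

\begin{prop}\label{key:prop}
For every geodesic space $X$ and every $t\geq 0$,
$$
\Omega_X(t)\leq 3\,\Omega_X\big(30\,\Omega_X(t)\big).
$$
\end{prop}

For a small cancellation group, Dehn's algorithm bounds $\Omega_X(t)$ in terms of the relators of length at most $2t$, up to an error which is a small multiple of $t$. Proposition~\ref{key:prop} removes this error, and gives:

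\begin{prop}\label{sc:prop}
Let $X$ be the Cayley graph of a $C'(1/2500)$ presentation with finitely many generators, and let $L$ be the set of lengths of the relators. Then $\Omega_X(t)\leq 40\,\ell_L(15t)$ for every $t\geq 0$.
\end{prop}

Both propositions are proved in Section~\ref{main:sec}. An estimate like the second one can also be obtained from Strebel's classification of triangles~\cite{Str}, and it is known that small cancellation groups with sparse relators are lacunary hyperbolic~\cite{TV,OOS}. What is new here is that such groups can be linear.

\subsection{Reflection groups}

Linearity comes from the following result, proved in Section~\ref{linear:sec}.

\begin{prop}\label{linear:prop}
Let $F$ be a subgroup of $\GL_m(\Z)$, and let $f\in\calR(F)$ satisfy $f(1)=1$. Then the group
$$
G=\big\langle F,\ s\ \big|\ s^2=1,\ \ (wsw^{-1}s)^2=1\ \text{ whenever } f(w)=0\big\rangle
$$
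embeds in $\GL_N(\Z)$ for some $N$.
\end{prop}

The group $G$ is the semidirect product of a right-angled Coxeter group by $F$, of the kind considered by Cornulier in~\cite{Cor}. When $F$ is infinite, so is the rank of the Coxeter group. We represent it by reflections, as in the work of Tits and Vinberg~\cite{Vin}, and the point is to choose a Cartan matrix of finite rank. Encoding Diophantine equations in matrix entries is a familiar device in the study of matrix semigroups (see \emph{e.g.}~\cite{BHHKP}).

\subsection{Decision problems}

Klarner, Birget and Satterfield~\cite{KBS} proved that freeness is undecidable for semigroups of integer matrices. To our knowledge the corresponding problem for groups was open (see~\cite{DF} for a survey of algorithms for linear groups). In Section~\ref{dec:sec} we prove:

\begin{teo}\label{dec:teo}
There exist $N$ and matrices $A_1,\dots,A_r\in\SL_N(\Z[T])$ such that the groups $H_n=\langle A_1(n),\dots,A_r(n)\rangle$, $n\in\N$, have the following properties:
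\begin{enumerate}
\item every $H_n$ is hyperbolic;
\item either $H_n$ is free on the given generators, or it contains an element of order two, and no algorithm decides from $n$ which case occurs;
\item no algorithm computes from $n$ a finite presentation of $H_n$.
\end{enumerate}
\end{teo}

Bridson and Wilton~\cite{BW} proved that presentations of finitely presentable groups of integer matrices cannot be computed when the size of the matrices is allowed to vary. In Theorem~\ref{dec:teo} the size is fixed and the groups are hyperbolic.

\subsection{Looking for small matrices}

Our construction gives a very large $N$, and we have not tried to optimize any constant. Since $\SL_2(\Z)$ is virtually free, Theorem~\ref{main:teo} requires $N\geq 3$. We do not know whether $N=3$ is possible.

\section{The main argument}\label{main:sec}

In this section we prove Propositions~\ref{key:prop} and~\ref{sc:prop}. We start by recording a standard fact.

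\begin{lemma}\label{polygon:lemma}
Let $\gamma$ be a concatenation of at most $2^q$ geodesics joining $x$ to $y$. Suppose that $\delta(\D)\leq\delta$ for every triangle $\D$ whose vertices are endpoints of these geodesics. Then every geodesic $[x,y]$ lies in $N_{q\delta}(\gamma)$, provided $q\geq 1$.
\end{lemma}

\begin{proof}
After adding constant geodesics, we may assume that there are exactly $2^q$ of them. The case $q=1$ is the hypothesis. If $q>1$, let $z$ be the endpoint of the first $2^{q-1}$ geodesics. Then $[x,y]\subseteq N_\delta([x,z]\cup[z,y])$, and induction applies to the two halves of $\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key:prop}]
Set $\lambda=\Omega_X(t)$, and assume $\lambda>0$. Let $\D$ be a triangle with vertices $a,b,c$ and $\pr(\D)\leq t$. Take $p\in[a,b]$, and set
$$
Y=[a,c]\cup[b,c],\qquad \mu=d(p,Y)\leq\lambda .
$$
It is enough to show that $\mu\leq 3\,\Omega_X(30\lambda)$. Let us call a path \emph{far} if its distance from $p$ is at least $\mu$. Every path in $Y$ is far.

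If $d(a,p)\leq 2\lambda$, set $x=x'=a$. Otherwise, let $x$ be the point of $[a,b]$ between $a$ and $p$ with $d(x,p)=2\lambda$, and choose $x'\in Y$ with $d(x,x')\leq\lambda$. In both cases $[x,x']$ is far. Define $y,y'$ in the same way with $b$ in place of $a$. Then
$$
d(x,y)\leq 4\lambda,\qquad d(p,x')\leq 3\lambda,\qquad d(x',y')\leq 6\lambda .
$$

We claim that $x'$ and $y'$ are joined by a far path of length at most $24\lambda$ made of at most three geodesics. This is clear if both lie on $[a,c]$ or both lie on $[b,c]$, so suppose they do not. Let $[x',c]$ and $[y',c]$ be the subsegments of these sides. If $d(x',c)\leq 8\lambda$, then $d(y',c)\leq 14\lambda$, and we take $[x',c]\cup[c,y']$.

Otherwise, let $z\in[x',c]$ satisfy $d(x',z)=8\lambda$. By the triangle inequality, the triangle $\D'=[x',c]\cup[c,y']\cup[y',x']$ has perimeter at most $\pr(\D)$, so $\delta(\D')\leq\lambda$. Since $d(z,[x',y'])\geq 2\lambda$, there is $z'\in[y',c]$ with $d(z,z')\leq\lambda$. We have
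$$
d(p,[z,z'])\geq 8\lambda-3\lambda-\lambda>\mu,\qquad
d(z',y')\leq\lambda+8\lambda+6\lambda=15\lambda .
$$
So the path $[x',z]\cup[z,z']\cup[z',y']$, with its first and last segments in $Y$, proves the claim.

Adding $[x,x']$ and $[y',y]$, we get a far path $\gamma$ from $x$ to $y$ made of at most five geodesics. Together with the subsegment $[x,y]$ of $[a,b]$, it forms a polygon of perimeter at most $30\lambda$. Every triangle spanned by vertices of this polygon also has perimeter at most $30\lambda$. Since $p\in[x,y]$, Lemma~\ref{polygon:lemma} gives
$\mu\leq d(p,\gamma)\leq 3\,\Omega_X(30\lambda)$.
\end{proof}

Consider now a presentation with cyclically reduced relators, and let $R$ be the set of all cyclic permutations of the relators and of their inverses. The condition $C'(\eta)$ means that every common prefix of two distinct words $r,r'\in R$ has length less than $\eta|r|$. For $\eta\leq 1/6$ we will use two standard facts.
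\begin{itemize}
\item[(SC1)] Every non-empty reduced word representing the identity has a subword which is a prefix of some $r\in R$ and is longer than $(1-3\eta)|r|$. This is Greendlinger's lemma~\cite[Theorem~V.4.4]{LS}.
\item[(SC2)] Every closed path of the Cayley graph labelled by a relator is an isometrically embedded circle (see \emph{e.g.}~\cite[Lemma~2.15]{GS}).
\end{itemize}

\begin{lemma}\label{dehn:lemma}
Under the assumptions of Proposition~\ref{sc:prop}, for every $t\geq 0$ we have
$$
\Omega_X(t)\leq\frac{t}{200}+6\,\ell_L(2t).
$$
\end{lemma}

\begin{proof}
Set $\eta=1/2500$, $\ell=\ell_L(2t)$ and $\rho=4\eta t+\ell$. Let $\D$ be a triangle with $\pr(\D)\leq t$. As a closed path, $\D$ is homotopic within its image to a closed edge path $\gamma$ of length at most $t$, or to a point. In the second case we let $\gamma$ be empty.

We contract $\gamma$ by Dehn's algorithm. At the $j$-th step we reduce the current path freely. If it is not trivial, we find a subpath as in (SC1), lying on a relator cycle $C_j$, and replace it by the complementary arc of $C_j$. The length drops by more than $(1-6\eta)|C_j|$, so
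$$
\sum_j|C_j|\leq\frac{t}{1-6\eta}\leq\frac{4t}{3}.
$$
In particular $|C_j|\leq\ell$. The new path lies within distance $3\eta|C_j|$ of the old one, so all the paths lie in $N_{4\eta t}(\D)$. Therefore
\begin{equation}\label{sum:eq}
\gamma=\sum_j C_j\quad\text{as $1$-chains modulo $2$},\qquad C_j\subseteq N_\rho(\D).
\end{equation}

Let $\sigma=[a,b]$ be a side of $\D$, let $Y$ be the union of the other two sides, and suppose that some $p\in\sigma$ satisfies
\begin{equation}\label{far:eq}
d(p,Y)>3\rho+\ell+2 .
\end{equation}
Then $p$ lies on an edge $e\subseteq\sigma$. Let $U$ be the set of vertices $v$ with $d(a,v)\leq d(a,e)$. Let $E$ be the set of edges which are contained in $N_\rho(\sigma)$ and have exactly one endpoint in $U$. If $x$ lies on an edge of $E$, then $|d(a,x)-d(a,p)|\leq 2$. A point of $\sigma$ within distance $\rho$ of $x$ is thus within distance $\rho+2$ of $p$, so
$$
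d(x,p)\leq 2\rho+2 .
$$

By~\eqref{far:eq}, no edge of $E$ meets $Y$. Moreover, $e$ is the only edge of $E$ contained in $\sigma$. Hence $\gamma$ crosses $E$ an odd number of times.

On the other hand, suppose that $C_j$ contains an edge of $E$. Then $C_j$ lies within distance $2\rho+2+\ell$ of $p$, so it misses $N_\rho(Y)$ by~\eqref{far:eq}. It follows that $C_j\subseteq N_\rho(\sigma)$. The edges of $C_j$ which belong to $E$ are then exactly those with one endpoint in $U$ and the other outside $U$, and there is an even number of them. This contradicts~\eqref{sum:eq}.

We conclude that $\delta(\D)\leq 3\rho+\ell+2=12\eta t+4\ell+2\leq t/200+6\ell$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sc:prop}]
Set $\lambda=\Omega_X(t)$. By Proposition~\ref{key:prop} and Lemma~\ref{dehn:lemma},
$$
\lambda\leq 3\,\Omega_X(30\lambda)\leq\frac{9}{20}\,\lambda+18\,\ell_L(60\lambda).
$$
Hence $\lambda\leq 40\,\ell_L(60\lambda)$, and $60\lambda\leq 15t$ because $\lambda\leq t/4$.
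\end{proof}

\section{Constructing linear groups}\label{linear:sec}

In this section we prove Proposition~\ref{linear:prop} and Theorem~\ref{scales:teo}. We write $\|A\|^2$ for the sum of the squares of the entries of a matrix $A$.

A group $F$ acts on functions $\psi\colon F\to\Z$ by $(g\psi)(h)=\psi(g^{-1}h)$. We need two observations about $\psi\in\calR(F)$. First, the function $g\mapsto\psi(g^{-1})$ belongs to $\calR(F)$, since the inverse transpose of a representation is a representation. Second, the translates of $\psi$ generate a finitely generated abelian group. Indeed, this holds for the entries of a representation, and it is preserved by sums and products.

\begin{proof}[Proof of Proposition~\ref{linear:prop}]
Let $Z$ be the set of $g\in F$ with $f(g)f(g^{-1})=0$, so that $1\notin Z$. Let $W$ be the right-angled Coxeter group with generators $s_g$, $g\in F$, in which two distinct generators $s_g,s_h$ commute exactly when $g^{-1}h\in Z$. The group $F$ acts on $W$ by left multiplication on the indices. Comparing presentations, we get $G=W\rtimes F$, with $s_g=gsg^{-1}$.

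Define $c\in\calR(F)$ by
\begin{equation}\label{cartan:eq}
c(g)=2\,f(g)^2f(g^{-1})^2\,\big(1-\|g-I\|^2-\|g^{-1}-I\|^2\big).
\end{equation}
The last factor is at most $-1$ when $g\neq 1$. Thus $c(g)=c(g^{-1})$ and
$$
c(1)=2,\qquad c(g)=0\ \text{ if } g\in Z,\qquad c(g)\leq-2\ \text{ otherwise}.
$$
Let $V$ be any finitely generated $F$-invariant additive subgroup of $\calR(F)$ containing $c$ and the constant function $\mathbf 1$. It is free abelian of finite rank. Let $s_g$ act on $V$ by
\begin{equation}\label{refl:eq}
s_g\psi=\psi-\psi(g)\cdot gc .
\end{equation}
Since $(gc)(h)=c(g^{-1}h)$, each of these maps is an involution, and $s_g,s_h$ commute if $g^{-1}h\in Z$. Also $hs_gh^{-1}=s_{hg}$ as maps of $V$. So we have an action of $G$ on $V$.

Write $|\cdot|$ for the length function of $W$. We claim that for $\sigma\in W$ and $g\in F$
\begin{equation}\label{pos:eq}
|s_g\sigma|>|\sigma|\quad\Longrightarrow\quad(\sigma\mathbf 1)(g)>0 .
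\end{equation}
The proof is Tits' classical induction on $|\sigma|$ (compare~\cite[Chapter~4]{BB}). The case $\sigma=1$ is clear. Otherwise, choose $h$ with $|s_h\sigma|<|\sigma|$, so that $h\neq g$. Let $\sigma'$ be the shortest element of the coset $\langle s_g,s_h\rangle\sigma$, and write $\sigma=\tau\sigma'$. Lengths add when $\sigma'$ is multiplied on the left by an element of $\langle s_g,s_h\rangle$. Hence $\tau$ has a reduced expression beginning with $s_h$, and none beginning with $s_g$. By induction, $\sigma'\mathbf 1$ is positive at both $g$ and $h$.

Set $\kappa=-c(g^{-1}h)$. The two reflections act on the pair $(\alpha,\beta)$ of values of a function at $g$ and $h$ by
$$
s_g\colon(\alpha,\beta)\mapsto(-\alpha,\ \beta+\kappa\alpha),\qquad
s_h\colon(\alpha,\beta)\mapsto(\alpha+\kappa\beta,\ -\beta).
$$
If $\kappa=0$, then $\tau=s_h$ and the value at $g$ does not change. If $\kappa\geq 2$, then $\tau$ is an alternating word, and we apply its letters one at a time, starting from a positive pair. Reflecting a positive coordinate makes it negative and does not decrease $\alpha+\beta$. The other coordinate, which is the next to be reflected, is therefore positive. The last letter applied is $s_h$, so the final value at $g$ is positive. This proves~\eqref{pos:eq}.

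Now let $\sigma\neq 1$, and choose $g$ with $|s_g\sigma|<|\sigma|$. Applying~\eqref{pos:eq} to $s_g\sigma$, we get
$$
(\sigma\mathbf 1)(g)=-(s_g\sigma\mathbf 1)(g)<0 .
$$
So no non-trivial element of $W$ fixes $\mathbf 1$. Since $F$ does fix $\mathbf 1$, the kernel of $G\to\GL(V)$ is contained in $F$. The direct sum of this representation and of the projection $G\to F\leq\GL_m(\Z)$ is therefore faithful.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{scales:teo}]
Add a variable $x_0$, and set
$$
Q(x_0,x_1,\dots,x_d)=(1-x_0)^2+x_0^2\,P(x_1,\dots,x_d)^2 .
$$
Then $Q\geq 0$, $Q(0)=1$, and the zeros of $Q$ are the zeros of $P$ with the coordinate $x_0=1$ added. With $k=1300$, we thus have $L=\{4k|x|:\ x\in\Z^{d+1},\ Q(x)=0\}$.

The matrices
$A=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
$B=\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$
freely generate a free group, and hence so do the unipotent matrices $B^iAB^{-i}$, $i\in\N$. Choose $k(d+1)$ of the latter, call them $u_{ij}$ with $1\leq i\leq k$ and $0\leq j\leq d$, and let $F\leq\SL_2(\Z)$ be the group they generate. For $x\in\Z^{d+1}$ set
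$$
w_x=\prod_{i=1}^{k}\big(u_{i0}^{x_0}\,u_{i1}^{x_1}\cdots u_{id}^{x_d}\big).
$$
Since $u_{ij}^n=I+n(u_{ij}-I)$, the entries of $w_x$ are integer polynomials in $x$. Let $e\colon F\to\Z^{d+1}$ be the homomorphism recording the exponent sums of $u_{10},\dots,u_{1d}$, so that $e(w_x)=x$. The function
\begin{equation}\label{f:eq}
f(g)=\|g-w_{e(g)}\|^2+Q(e(g))
\end{equation}
belongs to $\calR(F)$ and satisfies $f(1)=1$. Its zeros are exactly the elements $w_x$ with $Q(x)=0$.

Let $G$ be the group of Proposition~\ref{linear:prop}, and let $H_P$ be the kernel of the homomorphism $G\to\Z/2$ which kills $F$ but not $s$. After adding the determinant as a $1\times 1$ block, we may assume that $H_P\leq\SL_N(\Z)$.

We now find a presentation of $H_P$. The kernel of $F*\langle s\mid s^2\rangle\to\Z/2$ is free on the elements $u_{ij}$ and $v_{ij}=su_{ij}s$. Let $\bar w_x=sw_xs$ be the word obtained from $w_x$ by replacing each $u_{ij}$ with $v_{ij}$. Conjugation by $s$ inverts $(w_xsw_x^{-1}s)^2$, so
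\begin{equation}\label{pres:eq}
H_P=\big\langle u_{ij},\,v_{ij}\ \big|\ (w_x\bar w_x^{-1})^2=1\ \text{ whenever } Q(x)=0\big\rangle .
\end{equation}
The relator $r_x=(w_x\bar w_x^{-1})^2$ is cyclically reduced and has length $4k|x|$. By (SC2) and Proposition~\ref{sc:prop}, it only remains to check the condition $C'(1/2500)$.

Divide the generators into the $2k$ alphabets $U_i=\{u_{i0},\dots,u_{id}\}$ and $V_i=\{v_{i0},\dots,v_{id}\}$. A \emph{block} of the cyclic word $r_x^{\pm1}$ is a maximal subword written in a single alphabet. Every block has length $|x|$. The blocks of $r_x$ run twice through the alphabets in the cyclic order
$$
U_1,\dots,U_k,V_k,\dots,V_1,
$$
and those of $r_x^{-1}$ run through them in the opposite order.

Let $r,r'$ be cyclic permutations of $r_x^{\pm1}$ and $r_{x'}^{\pm1}$ with a common prefix longer than $2|x|$. This prefix contains a whole block of $r$ together with one letter on each side, so this is also a block of $r'$. The two adjacent letters determine the cyclic order, and hence the sign of the exponent. The block then shows that $x=x'$. Finally, its alphabet determines its position in the cyclic word up to a half turn, which is a symmetry of that word. Hence $r=r'$. Common prefixes of distinct words thus have length at most $2|x|=|r|/2600$, as required.
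\end{proof}

\section{Asymptotic cones}\label{cones:sec}

In this section we prove Theorem~\ref{main:teo}. Let $X$ and $L$ be as in Theorem~\ref{scales:teo}, and let $C$ be the asymptotic cone of $X$ defined by $\omega$ and $(t_n)$. Set
$$
\Lambda(C)=\Big\{\olim\frac{l_n}{t_n}:\ l_n\in L\Big\}\cap(0,\infty).
$$
The next lemma shows that the geometry of $C$ determines this set up to bounded ratios. Bowditch~\cite{Bow} used the lengths of relators in a similar way to distinguish groups up to quasi-isometry.

\begin{lemma}\label{cone:lemma}
The following facts hold.
\begin{enumerate}
\item If $l\in\Lambda(C)$, then $C$ contains an isometrically embedded circle of length $l$.
\item If $\Lambda(C)=\emptyset$, then $C$ is a real tree.
\item For every $K\geq 1$ there is $K'\geq 1$, depending only on $K$, with the following property. If a circle of length $l$ admits a $K$-bi-Lipschitz embedding in $C$, then $\Lambda(C)$ meets $[l/K',K'l]$.
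\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take the $\omega$-limit of the circles provided by Theorem~\ref{scales:teo}, translated so as to pass through the identity.

For every $T>0$, the number $\olim\ell_L(15Tt_n)/t_n$ is either $0$ or an element of $\Lambda(C)$. So Theorem~\ref{scales:teo} gives
\begin{equation}\label{limit:eq}
\olim\frac{\Omega_X(Tt_n)}{t_n}\leq 40\,\sup\big(\Lambda(C)\cap(0,15T]\big),
\end{equation}
where $\sup\emptyset=0$.

Recall that if $\delta(\D)\leq\delta$ for all triangles with vertices among $x,y,z,w$, then the Gromov products satisfy
$$
(x|z)_w\geq\min\{(x|y)_w,(y|z)_w\}-3\delta .
$$
If $\Lambda(C)=\emptyset$, then by~\eqref{limit:eq} all quadruples in $C$ satisfy this inequality with $\delta=0$. Since $C$ is geodesic, it is a real tree. This proves (2).

For (3), choose first an integer $q\geq 1$ and then $K'\geq 30K$ so that
$$
\varepsilon:=\frac{41q}{K'}+\frac{K}{2^{q}}<\frac{1}{12K^3}.
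$$
Suppose that $\Lambda(C)$ misses $[l/K',K'l]$. Identify the circle with its image in $C$, and mark $2^{q+1}$ points which are equally spaced for the metric of the circle. Represent each of them by a sequence in $X$. For $\omega$-almost every $n$, every triangle spanned by the $n$-th representatives has perimeter at most $2Klt_n$. By~\eqref{limit:eq}, it then satisfies $\delta(\D)\leq 41lt_n/K'$.

Let $x,y$ be antipodal marked points, and let $z\in C$ be the limit of the midpoints of geodesics between their representatives. Then $d(z,x)=d(z,y)\geq l/(4K)$. By Lemma~\ref{polygon:lemma}, there are points $p,p'$, one on each arc from $x$ to $y$, within distance $\varepsilon l$ of $z$. They are joined by an arc of the circle of length at most $2K\varepsilon l$, and this arc contains $x$ or $y$. Therefore
$$
\frac{l}{4K}\leq d(z,\{x,y\})\leq\varepsilon l+2K^2\varepsilon l\leq 3K^2\varepsilon l,
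$$
which contradicts the choice of $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:teo}]
We apply Theorem~\ref{scales:teo} to
$$
P(j,q,m,y)=\big(m-(2j+1)^4(2q+1)^4-(2j+1)\big)^2+\big(y-\varphi(m)\big)^2 .
$$
The values taken by $m$ on the zeros of $P$ form the set
$$
M=\{a^4+b:\ a\geq 1 \text{ odd},\ b\in\Z,\ b\mid a\}\subseteq\N .
$$
At a zero we have $|j|,|q|\leq m+1$ and $y=\varphi(m)$. Let $\theta=(1+\sqrt5)/2$ and $\beta=5200/\sqrt5$. Then each $m\in M$ contributes finitely many elements to $L$, and these are all of the form $(1+o(1))\,\beta\theta^m$ as $m\to\infty$.

Fix $\omega$. Given integers $m_n\to\infty$, let $C$ be the cone with scaling factors $t_n=\beta\theta^{m_n}$. By the above,
\begin{equation}\label{spectrum:eq}
\Lambda(C)=\{\theta^{\,b}:\ b\in\Z,\ m_n+b\in M\ \text{for $\omega$-almost every } n\}.
\end{equation}

First take $m_n=(2n)^4$. The set $M$ is contained in the union of the intervals $[a^4-a,a^4+a]$ with $a$ odd, so the distance from $m_n$ to $M$ diverges. Thus $\Lambda(C)=\emptyset$, and $C$ is a real tree by Lemma~\ref{cone:lemma}. So $H_P$ is lacunary hyperbolic. It is not hyperbolic, because $P$ has infinitely many zeros.

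Next, choose odd primes $p_1<p_2<\cdots$ with $p_{i+1}>2p_1\cdots p_i$. For an infinite set $S$ of positive integers, let $a_n$ be the product of the $p_i$ with $i\in S$ and $i\leq n$. Let $C_S$ be the cone obtained from $m_n=a_n^4$. The gaps between the intervals above diverge, so~\eqref{spectrum:eq} gives
$$
\Lambda(C_S)=\{\theta^{\,b}:\ b\in D_S\},\qquad
D_S=\{b\in\Z:\ b\mid a_n\ \text{for some } n\}.
$$
Suppose that $C_S$ and $C_{S'}$ are bi-Lipschitz equivalent. By parts (1) and (3) of Lemma~\ref{cone:lemma}, the sets $D_S$ and $D_{S'}$ are at finite Hausdorff distance. If $i\in S\setminus S'$, then $p_i\in D_S$, while every element of $D_{S'}$ has absolute value less than $p_i/2$ or greater than $2p_i$. Hence $S\setminus S'$ is finite, and by symmetry so is $S'\setminus S$. The cones $C_S$ therefore fall into $2^{\aleph_0}$ bi-Lipschitz classes.

Finally, the matrices of $H_P$ which are congruent to $I$ modulo $3$ form a torsion-free subgroup of finite index. Its asymptotic cones are bi-Lipschitz equivalent to the corresponding cones of $H_P$. Since a geodesic space homeomorphic to a real tree is a real tree, this subgroup has all the required properties.
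\end{proof}

\section{Some consequences for decision problems}\label{dec:sec}

In this section we prove Theorem~\ref{dec:teo}. We use Matiyasevich's theorem on single-fold representations (see~\cite{Mat}): for every recursively enumerable set $S\subseteq\N$ there is an integer polynomial $D$ such that the equation
\begin{equation}\label{mat:eq}
D(n,x_1,\dots,x_m,2^{x_1},\dots,2^{x_m})=0
\end{equation}
has exactly one solution $x\in\N^m$ if $n\in S$, and none if $n\in\N\setminus S$. The function $2^x$ is not available in $\calR(\Z)$, so we first replace it by $\varphi$, with the usual method of Pell equations.

\begin{lemma}\label{dioph:lemma}
For every recursively enumerable set $S\subseteq\N$ there are $d$ and a polynomial $P_T$ in the variable $T$, with coefficients in $\calR(\Z^d)$, such that for every $n\in\N$ the zero set of $P_n$ is finite, and is non-empty exactly when $n\in S$.
\end{lemma}

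\begin{proof}
We recall the following facts (see~\cite[Section~2]{Dav}). For $a\geq 2$, the solutions in $\N$ of $\xi^2-(a^2-1)\upsilon^2=1$ form a sequence $(\xi_i,\upsilon_i)_{i\geq 0}$ with $\upsilon_0=0$, $\upsilon_1=1$, $\upsilon_{i+1}=2a\upsilon_i-\upsilon_{i-1}$, and
$$
\upsilon_i\equiv i\pmod{a-1},\qquad \xi_i-(a-2)\upsilon_i\equiv 2^i\pmod{4a-5}.
$$
The recurrence gives $(2a-1)^{i-1}\leq\upsilon_i\leq(2a)^{i-1}$ for $i\geq 1$.

Given $x\in\N$, consider the following conditions on $a,\xi,\upsilon,z\in\N$:
\begin{gather*}
a=\varphi(2x+10),\qquad \xi^2-(a^2-1)\upsilon^2=1,\\
\upsilon\equiv x\pmod{a-1},\qquad \upsilon\leq\varphi(a),\\
z\equiv\xi-(a-2)\upsilon\pmod{4a-5},\qquad z<4a-5 .
\end{gather*}
Here $a\geq 55\cdot 2^x$, so $x<a-1$ and
$$
\upsilon_x\leq(2a)^x\leq 2^{(a-2)/2}\leq\varphi(a).
$$
On the other hand, $\upsilon_i\geq(2a-1)^{a-2}>\varphi(a)$ for $i\geq a-1$. The conditions thus have exactly one solution, in which $(\xi,\upsilon)=(\xi_x,\upsilon_x)$ and $z=2^x$.

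We use these conditions to eliminate the powers of $2$ from~\eqref{mat:eq}. We then introduce new variables for the arguments of $\varphi$, for the quotients in the congruences and for the differences in the inequalities. All of them are determined by the old variables. Finally, we express the non-negativity of a variable by writing it as a sum of four squares, which can be done in only finitely many ways. The sum of the squares of the resulting equations is the required $P_T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dec:teo}]
Let $S$ be recursively enumerable but not recursive, and let $P_T$ be given by Lemma~\ref{dioph:lemma}. We carry out the construction of Section~\ref{linear:sec} for all the $P_n$ at once.

The group $F$ does not depend on $n$. By~\eqref{f:eq} and~\eqref{cartan:eq}, the function $c$ is a polynomial in $n$ with coefficients in $\calR(F)$. Let $V$ be generated by $\mathbf 1$ and by the translates of these coefficients, and fix a basis of $V$. Then $F$ acts by matrices which do not depend on $n$, and by~\eqref{refl:eq} the matrix of $s$ is an integer polynomial in $n$. So the generators $u_{ij},v_{ij}$ of $H_n=H_{P_n}$ are the values at $n$ of fixed matrices $A_1,\dots,A_r\in\SL_N(\Z[T])$.

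Each $P_n$ has finitely many zeros, so $H_n$ is hyperbolic by Theorem~\ref{scales:teo}. If $n\notin S$, the presentation~\eqref{pres:eq} has no relators, and $H_n$ is free on the given generators. If $n\in S$, there is a relator $r_x$. The element $w_x\bar w_x^{-1}=s_{w_x}s_1$ is then a product of two distinct commuting Coxeter generators, so it has order two. As $S$ is not recursive, this proves (1) and (2).

Finally, $u_{10}$ has exponent sum $2$ in every relator. So the abelianization of $H_n$ has rank $r$ if and only if $n\notin S$. This rank can be computed from any finite presentation, and (3) follows.
\end{proof}

\end{document}
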